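\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\bg}{\mathbf g}
\newcommand{\bh}{\mathbf h}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\epsilon}{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{proposition}[theorem]{\sc Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Smooth naked singularities in vacuum]{Smooth naked singularities in vacuum by gluing to a Schwarzschild end}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every space dimension $n\geq4$ we construct smooth, complete, one-ended vacuum initial data, exactly Schwarzschild outside a compact set, whose maximal development has an incomplete future null infinity. The cause is a curvature singularity visible from infinity. The singularity is that of an explicit self-similar metric. We glue this metric to a Schwarzschild spacetime along a single light ray, and we complete the data by a gluing which needs no smallness.
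\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The gluing method of Corvino and Schoen \cite{Corvino}, \cite{CS}, \cite{CD2} changes a solution of the constraint equations on a chosen region and nowhere else. One of its main uses is to make a given piece of geometry part of an isolated system, by attaching an exact Schwarzschild or Kerr end to it. Gluing, in this form or along null hypersurfaces, has produced asymptotically simple spacetimes \cite{CD1} and examples of vacuum collapse \cite{LY}, \cite{KU}, including extremal black holes \cite{Cz}. Delay \cite{Delay} showed that an inequality on the scalar curvature can be carried through the gluing of two nearby metrics.

In this paper an inequality, the dominant energy condition, serves as an intermediate step in the gluing of vacuum data which are far apart. We apply this to a basic question on Penrose's weak cosmic censorship \cite{Pen69}: can smooth data for an isolated vacuum system develop a naked singularity? We show that they can, in every spacetime dimension from five on.\\

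Let $(g,k)$ be initial data on a manifold $M$ of dimension $n$. Our sign is such that $k>0$ means expansion towards the future. We set
$$
2\mu=R(g)+(\Tr_gk)^2-|k|^2_g,\qquad J=\div_gk-d\Tr_gk,
$$
and the data are {\it vacuum} if $\mu=0$ and $J=0$. The future null expansion of a hypersurface $S\subset M$ with unit normal $\nu$ is
$$
\theta^+=H+\Tr_Sk,\qquad H=\div_S\nu .
$$
Smooth always means $C^\infty$. Our tool, proved in Section \ref{sec:compact}, is the following.

\begin{theorem}\label{thglue}
Let $n\geq3$ and let $W\subset M$ be a compact connected domain with smooth non-empty boundary. Let $(g,k)$ be smooth vacuum data on a neighbourhood of $M\setminus\operatorname{int}W$. Assume $\theta^+>0$ on $\partial W$, for the normal pointing into $W$. Then for any neighbourhood $W'$ of $W$ there exist smooth vacuum data on $M$ equal to $(g,k)$ outside $W'$.
\end{theorem}

Consider now data which coincide, outside a compact set, with a static slice of the Schwarzschild metric
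$$
-(1-2mr^{2-n})du^2-2\,du\,dr+r^2g_{\mathbb S^{n-1}} .
$$
Their maximal globally hyperbolic development contains the far part of each cone $\{u=u_1\}$ with $u_1$ negative enough. From each point of such a cone, issue the future ingoing radial null geodesic, normalized by $\dot u=1$. Following Christodoulou \cite{Chr99} (see also \cite{RSR}), {\it future null infinity is incomplete} if there are points of the cone tending to infinity for which these geodesics, maximally extended in the development, have uniformly bounded affine length. Here is our main result.

\begin{theorem}\label{thmain}
For every $n\geq4$ there exist smooth, complete, connected vacuum data $(M^n,g,k)$ with the following properties.
\begin{enumerate}
\item $M$ has one end, and outside a compact set $(g,k)$ is a static Schwarzschild slice of positive mass.
\item The maximal globally hyperbolic development has an incomplete future null infinity.
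\item Each null geodesic of the sequence giving {\rm(2)} has in its past a timelike geodesic of finite length along which the Kretschmann scalar equals $C\tau^{-4}$. Here $C>0$ and $\tau$ is the remaining proper time.
\end{enumerate}
\end{theorem}

For $n=4$, $M$ is $\mathbb{CP}^2\#\overline{\mathbb{CP}^2}$ minus a point, and the singularity forms when a two-sphere shrinks to a point.

To our knowledge these are the first naked singularities arising from smooth asymptotically Euclidean vacuum data, in any dimension. The closest rigorous result is that of Rodnianski and Shlapentokh-Rothman \cite{RSR}, \cite{SR}, for $n=3$. Their vacuum solutions, like the scalar field solutions of Christodoulou \cite{Chr94}, have limited regularity across the past light cone of the singularity, so the data are not smooth. An and Zhang \cite{AZ} found self-similar vacuum examples on $\R^3\times\mathbb S^2$ by a partly numerical argument; their end is not Euclidean. Smooth examples are known for a perfect fluid \cite{GHJ}, and there is numerical evidence in vacuum for $n=4$ \cite{BCS}, \cite{FKT}.\\

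The singular model is given in Section \ref{sec:model}. It is a five-dimensional vacuum metric with rational coefficients, smooth across both light cones of its singular point. The sections of these cones are lens spaces, so the model cannot be glued to Schwarzschild on an annulus. But an observer needs only one light ray to see the singularity. Near a ray, after a large boost, both spacetimes are almost flat \cite{Pen76}, and they can be joined by a thin neck. We give this neck the shape of a catenoid and let it open into the white hole region of Schwarzschild. The resulting boundary has $\theta^+>0$, and Theorem \ref{thglue} fills in the rest. This is done in Section \ref{sec:end}. The filling lies outside the past of the ray, so its evolution plays no role in Section \ref{sec:scri}, where the proof is finished.\\

The theorem has limits. It does not cover $n=3$. The manifold is not $\R^n$, and the data contain past trapped surfaces. We claim no stability, so the censorship conjecture for generic data is not contradicted. What we show is that, for $n\geq4$, genericity cannot be dropped from it, even for smooth vacuum data with an exact Schwarzschild end.

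\section{Gluing on a compact set}\label{sec:compact}

We first extend the data with matter, and then replace the matter by gravitational waves. That fast waves act as null dust is classical \cite{CB}, \cite{Burnett}. It has been used for the constraints near flat data in \cite{CR} and \cite{Touati}; compare also \cite{Lohkamp} for the scalar curvature.

\subsection{Variables and spaces}

Fix a metric $g_0$ with connection $\nabla$, and let $\varkappa=\det g/\det g_0$. We describe the data by the Landau--Lifshitz variables
$$
D=(\fg,\pi),\qquad \fg^{ij}=\varkappa\, g^{ij},\qquad \pi^{ij}=\sqrt\varkappa\,\big(k^{ij}-(\Tr_gk)g^{ij}\big),
$$
and we put $\Phi(D)=(-2\varkappa\mu,\sqrt\varkappa\,J^i)$. The second order terms of $R(g)$ are $(g^{ia}g^{jb}-g^{ij}g^{ab})\nabla_i\nabla_jg_{ab}$, and those of $\nabla_i\nabla_j\fg^{ij}$ are $-\varkappa$ times the same. Hence $\Phi$ is semilinear:
\begin{equation}\label{semilin}
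\Phi(D)=PD+N(D),\qquad PD=(\nabla_i\nabla_j\fg^{ij},\nabla_j\pi^{ij}).
\end{equation}
Here $N$ is a polynomial of degree two in $(\nabla\fg,\pi)$, with coefficients smooth in $(x,\fg)$. We denote its quadratic part by $N_2(x,\fg)$.

Let $A$ be a compact connected domain with smooth boundary, and fix $p>n$. Let $Y^j$ be the space of pairs (function, vector field) of class $W^{j,p}$ on $M$ which vanish outside $A$. Let $X^j$ be the space of pairs $\omega=(\fh,\varpi)$ of symmetric tensors of class $W^{j+2,p}\times W^{j+1,p}$ which vanish outside $A$.

\begin{proposition}\label{param}
There is an operator $S$, bounded from $Y^j$ to $X^j$ for all $j\geq0$, such that $PS=\mathrm{Id}+K$ with $K$ bounded from $Y^j$ to $Y^{j+1}$. If $f\in Y^0$ and if $D$ and $\Phi(D+Sf)$ are smooth, then $Sf$ is smooth.
\end{proposition}

\begin{proof}
We use the conic kernels of \cite{MT}, \cite{MOT}. Let $a$ be smooth on $\R^n\setminus\{0\}$, homogeneous of degree $-n$, supported in $\{x^n\geq0\}$, and of integral one on the unit sphere. Put $E^i=ax^i$ and $E^{ij}=ax^ix^j$. Then $\partial_jE^{ij}=E^i$ and $\partial_iE^i=\delta_0$. So
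$$
(f_0,f^i)\longmapsto\big(E^{ij}*f_0,\ E^i*f^j+E^j*f^i-E^{ij}*\partial_lf^l\big)
$$
is a right inverse of the flat $P$ which preserves support in $\{x^n\geq0\}$. It gains $(2,1)$ derivatives locally, by the Calder\'on--Zygmund theorem. Cover $A$ by charts in which it is the whole chart or $\{x^n\geq0\}$. Split $f$ by a partition of unity, apply this operator to each piece, multiply by a cutoff equal to one near the support of that member of the partition, and add. This defines $S$, and the errors are of lower order.

If $f\in Y^j$ then $N(D+Sf)\in W^{j+1,p}$, because $p>n$. By \eqref{semilin}, $f=\Phi(D+Sf)-PD-Kf-N(D+Sf)$ is then in $Y^{j+1}$. This proves the last claim.
\end{proof}

\begin{proposition}\label{onto}
Let $D$ be smooth near $A$ and let $B\subset A$ be an open ball. Let $L\omega=\Phi'(D)\omega+Z\fh$, where $Z$ is a bounded field of linear maps. There is a finite dimensional space $\mathcal E$ of pairs $(w,e)\in C^\infty_c(\operatorname{int}A)\times C_c^\infty(B)$ such that
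$$
Y^0\times\mathcal E\longrightarrow Y^0,\qquad (f,w,e)\longmapsto L(Sf+w)-e
$$
has a bounded right inverse. If $Z=0$ the same holds with $Y^j$ in place of $Y^0$.
\end{proposition}

\begin{proof}
The operator $LS$ is the identity plus a compact operator. It is thus enough to show that a pair $(\alpha,\beta)\in L^{p'}(A)$ which vanishes on $B$ and solves $L^*(\alpha,\beta)=0$ in $\operatorname{int}A$ is zero. This equation expresses the symmetric part of $\nabla\beta$ linearly in $(\alpha,\beta)$, with smooth coefficients. It expresses $\nabla^2\alpha$ linearly in $\zeta=(\alpha,\beta,\nabla\alpha,\nabla\beta)$, with smooth coefficients except for the term $Z^*(\alpha,\beta)$. As for Killing fields, differentiating the first relation gives $\nabla^2\beta$ in terms of $\zeta$. So $\nabla\zeta$ is linear in $\zeta$. It follows that $\zeta\in L^{p'}_{loc}$, then that $\zeta\in W^{1,p'}_{loc}$ with $|\nabla\zeta|\leq C|\zeta|$. Since $\zeta=0$ on $B$, Gronwall's lemma along almost every line in charts gives $\zeta=0$. If $Z=0$, then $LS-\mathrm{Id}$ maps $Y^j$ to $Y^{j+1}$, which gives the last claim.
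\end{proof}

\subsection{The gluing}

Three propositions are needed. The first is the usual deformation of \cite{CS}, \cite{CD2}, with the obstruction moved into $B$. It will serve in Section \ref{sec:end}. The other two prove Theorem \ref{thglue}.

\begin{proposition}\label{small}
Let $D$, $A$, $B$ be as above and let $j\geq0$. Let $D'$ be smooth and $C^{j+2}$ close to $D$ near $A$, and let $y$ be smooth and small in $Y^j$. Then there is a smooth $\omega$, small in $X^j$, with $\Phi(D'+\omega)=\Phi(D')+y$ outside $B$.
\end{proposition}

\begin{proof}
Solve $\Phi(D'+Sf+w)-\Phi(D')-e=y$ by the implicit function theorem, using Proposition \ref{onto}. Smoothness follows from Proposition \ref{param}.
\end{proof}

\begin{proposition}\label{waves}
Let $n\geq3$ and let $O$ be a non-empty open set with $\overline O\subset\operatorname{int}A$. Let $D$ be smooth data on $M$, vacuum outside $O$, with $\mu>|J|$ in $O$. Then there exist smooth vacuum data equal to $D$ outside $A$.
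\end{proposition}

\begin{proof}
We take $g_0=g$. At a point of $O$, the covector $J/\mu$ is interior to a simplex inscribed in the unit sphere. Extend the $n+1$ vertices to fields $d\varphi/|d\varphi|$ near this point. With a partition of unity by squares we obtain a locally finite decomposition on $O$,
$$
(\mu,J)=\sum_la_l^2\,(1,\nu_l),\qquad \nu_l=d\varphi_l/|d\varphi_l|,
$$
where each $a_l$ is smooth and supported in a small ball of $O$. By Dini's theorem $\sum a_l^2$ converges uniformly on $A$. Choose $B$ so that the $n+1$ amplitudes coming from one simplex are positive on $\overline B$. For small $e$ supported in $B$, we adjust these amplitudes so that
$$
\sum_l a_l(e)^2(-2,\nu_l)=\Phi(D)+e .
$$

Near the support of $a_l$ let $E_l=e_1\otimes e_1-e_2\otimes e_2$, with $e_1,e_2$ orthonormal and orthogonal to $\nu_l$. Consider the value $q_l=(-2\nu_l\otimes E_l,E_l)$ of $(\nabla\fg,\pi)$. Then
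\begin{equation}\label{N2}
N_2(x,\fg)(q_l)=(4,-2\nu_l).
\end{equation}
Indeed $N_2$ is a universal pointwise expression, so it can be evaluated at $s=0$ on the data
$$
g=ds^2+e^{2s}dx_1^2+e^{-2s}dx_2^2+dx_3^2+\dots,\qquad\pi=\partial_1^2-\partial_2^2,
$$
with flat $g_0$. There $PD=0$, $R(g)=-2$, $\Tr_gk=0$, $|k|^2=2$ and $J=-2\,ds$.

For $\ell\leq\infty$ put $Q_\ell(\fh,e)=\frac12\sum_{l\leq\ell}a_l(e)^2N_2(x,\fg+\fh)(q_l)$. By \eqref{N2},
\begin{equation}\label{Qinf}
\Phi(D)+Q_\infty(0,e)=-e .
\end{equation}
Take $\mathcal E$ from Proposition \ref{onto}, with $Z=\partial_\fh Q_\infty(0,0)$. Let $\mathcal H$ be the space of pairs of class $C^{1,\gamma}\times C^{0,\gamma}$ vanishing outside $A$, where $0<\gamma<1-n/p$. For small $\xi=(f,w,e)\in Y^0\times\mathcal E$ and $z\in\mathcal H$, write $\omega=(\fh,\varpi)=Sf+w+z$ and
$$
G_\ell(\xi,z)=P(D+Sf+w)+N(D+\omega)+Q_\ell(\fh,e)\in Y^0 .
$$
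By \eqref{Qinf}, $G_\infty(0,0)=0$ and $\partial_\xi G_\infty(0,0)$ has a right inverse. Also $G_\ell\to G_\infty$ in $C^1$ near the origin. We can therefore fix a large finite $\ell$, a closed ball $\mathcal B$ about $0$ in $\mathcal H\times Y^0$, and a small continuous solution $\xi(z,y)$ of $G_\ell(\xi,z)=y$ on $\mathcal B$.

Multiply the $\varphi_l$, $l\leq\ell$, by positive constants, so that $|d\varphi_l|\neq|d\varphi_{l'}|$ wherever the supports of two different amplitudes meet. For large $\lambda$ define
$$
\Psi_\lambda=\sum_{l\leq\ell}a_l(e)\Big(\frac{2\cos(\lambda\varphi_l)}{\lambda|d\varphi_l|}E_l,\ \sin(\lambda\varphi_l)E_l\Big).
$$
Adding $\Psi_\lambda$ changes $\fg$ by $O(1/\lambda)$, and $(\nabla\fg,\pi)$ by $\sum a_l(e)\sin(\lambda\varphi_l)q_l+O(1/\lambda)$. Moreover $P\Psi_\lambda$ is bounded, because $E_l(d\varphi_l,\cdot)=0$. Consider the remainder
$$
r_\lambda=P\Psi_\lambda+N(D+\omega+\Psi_\lambda)-N(D+\omega)-Q_\ell(\fh,e).
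$$
Up to $O(1/\lambda)$, it is a finite sum of sines and cosines of $\lambda\varphi_l$, $2\lambda\varphi_l$ and $\lambda(\varphi_l\pm\varphi_{l'})$, $l\neq l'$. The coefficients are bounded in $C^{0,\gamma}$, and the phases have no critical point on their supports. So $r_\lambda\to0$ weakly in $Y^0$, uniformly for $(z,y)\in\mathcal B$.

The operators $S:Y^0\to\mathcal H$ and $K:Y^0\to Y^0$ are compact. For large $\lambda$, the map $(z,y)\mapsto(-Sr_\lambda,Kr_\lambda)$ is thus a continuous compact map of $\mathcal B$ into itself. By Schauder's theorem it has a fixed point. There,
$$
\Phi(D+\omega+\Psi_\lambda)=y+Pz+r_\lambda=0 .
$$
Since $\omega=S(f-r_\lambda)+w$, the solution is smooth by Proposition \ref{param}.
\end{proof}

\begin{proposition}\label{matter}
Under the assumptions of Theorem \ref{thglue}, the data on $M\setminus\operatorname{int}W$ extend smoothly to $M$ with $\mu>|J|$ in $\operatorname{int}W$.
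\end{proposition}

\begin{proof}
Let $s$ be the signed distance to $\partial W$, positive in $W$, and let a prime denote $\partial_s$. Near $s=0$ write $g=ds^2+\gamma$ and $k=f\,ds^2+2\,ds\,\beta+\kappa$. Put $\mathrm{II}=\gamma'/2$, $H=\Tr_\gamma\mathrm{II}$ and $\Pi=\Tr_\gamma\kappa$. Then
\begin{align*}
2\mu&=-2H'+2f\Pi+R(\gamma)-H^2-|\mathrm{II}|^2+\Pi^2-|\kappa|^2-2|\beta|^2,\\
J_s&=-\Pi'+fH+\div_\gamma\beta-\langle\mathrm{II},\kappa\rangle,\\
J^\top&=\beta'+H\beta+\div_\gamma\kappa-d^\top(f+\Pi).
\end{align*}
Fix $b_0>0$ with $\Pi-H+2b_0>0$ near $s=0$. Let $b(s)=b_0e^{1/s_0-1/s}$ on $(0,s_0]$, $b=0$ for $s\leq0$, and $w=-\frac1{n-1}\int_0^sb$. Replace $(\gamma,\kappa,f)$ by
$$
\Big(e^{2w}\gamma,\ e^{2w}\big(\kappa+\tfrac b{n-1}\gamma\big),\ f+Cb\Big).
$$
This changes $(H,\Pi)$ into $(H-b,\Pi+b)$. As the original data are vacuum, the new ones satisfy
$$
\mu+J_s=Cb\,\theta^++O(b),\qquad \mu-J_s=2b'+O\big((1+C)b\big),\qquad J^\top=O(b).
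$$
Here $\theta^+=H+\Pi$ is positive, and the constants do not depend on $C$ or on small $s_0$. We have $b'\geq b/s_0^2$. Taking $C$ large and then $s_0$ small, we get $\mu>|J|$ for $0<s\leq s_0$. The new data also have $\Pi>|H|$ for $s$ in a short interval $I$ ending at $s_0$.

Extend them smoothly to the rest of $W$ in any way. For a large constant $\phi_0$, the data $(g,k+\phi_0g)$ satisfy $\mu>|J|$ on $W$. Let $\phi$ increase from $0$ to $\phi_0$ as $s$ crosses the middle third of $I$, and be constant on either side. Then $(g,k+\phi g)$ satisfies $\mu>|J|$ in $\operatorname{int}W$, except perhaps in this middle third. Finally add $\psi(s)ds^2$ to $k$, with $\psi\geq0$ supported in $I$. By the formulas above, this raises $\mu-|J|$ by at least $\psi(\Pi-|H|)$. It suffices to take $\psi$ large on the middle third.
\end{proof}

Theorem \ref{thglue} follows from the last two propositions, with $O=\operatorname{int}W$ and $A\subset W'$.

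\section{A self-similar singularity}\label{sec:model}

\subsection{The metric}

For $1<s_0<\sqrt3$ let $b=(s_0^2-1)^2/(s_0^2+1)$, so that $0<b<1$. Let $g_b$ be the metric of curvature $4-b$ on $\mathbb S^2$. Let $\vartheta$ be a connection form on a circle bundle over $\mathbb S^2$, such that $d\vartheta$ is twice the area form of $g_b$. For $s>s_0$ put
$$
h=\frac{ds^2}{G}+G\,\vartheta^2+(s^2-1)g_b,\qquad G(s)=\frac{(s^2-1)^2-b(s^2+1)}{s^2-1}.
$$
This is the Riemannian Taub--NUT--anti-de Sitter metric \cite{PP}, \cite{CEJM} with NUT parameter $1$ and mass parameter $0$. It satisfies $\Ric(h)=-3h$.

The circles close up smoothly at $s=s_0$ if their $\vartheta$-length is $4\pi/G'(s_0)$. Since $\int_{\mathbb S^2}d\vartheta=8\pi/(4-b)$, the degree of the bundle must then be, up to sign,
$$
\frac{2G'(s_0)}{4-b}=\frac{4s_0(s_0^2+3)}{3+6s_0^2-s_0^4}.
$$
This expression equals $2$ at $s_0=1$ and $2\sqrt3$ at $s_0=\sqrt3$. We fix $s_0$ for which it equals $3$. Then $h$ is a smooth complete metric on a plane bundle over $\mathbb S^2$. The zero section, called the bolt, is a totally geodesic round sphere. So $h$ is not hyperbolic at its points, and the Weyl tensor $\mathrm W_h$ does not vanish there.

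The Lorentzian cone $-d\tau^2+\tau^2h$, $\tau>0$, is Ricci flat, with Kretschmann scalar $|\mathrm W_h|^2\tau^{-4}$. We orient time so that $\tau$ decreases. Such cones are the ambient metrics of Fefferman and Graham \cite{FG}. In general they are not smooth at the light cone $s=\infty$. This one is, because $G$ is even. Indeed, put
$$
T=-\tau s,\quad \rho=\tau\sqrt{s^2-1},\quad z=T/\rho,\quad \sigma=b(2z^2-1),\quad F=1+\sigma(1-z^2).
$$
Then $G=(s^2-1)F$, and substitution turns the cone into
\begin{equation}\label{model}
\bg_*=-dT^2+d\rho^2+\frac\sigma F\,(dT-z\,d\rho)^2+\rho^2\,(g_b+F\vartheta^2).
\end{equation}
Let $c=s_0/\sqrt{s_0^2-1}>1$. The cone is the region $-c\leq z<-1$, with the bolt at $z=-c$. But $F$ is even, and $F\geq1-b$ on $[-1,1]$, so $F>0$ on $(-c,c)$. The $(T,\rho)$ part of \eqref{model} has determinant $-1/F$. Hence $\bg_*$ is an analytic Lorentzian metric on
$$
\mathcal S=\{\rho>0,\ -c\leq z<c\},
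$$
and it is Ricci flat by analyticity. The dilations of $(T,\rho)$ are homotheties. The singular point is $T=\rho=0$.

The $(T,\rho)$ part of the inverse metric is $-\partial_T^2+\partial_\rho^2-\sigma(\partial_T+z\partial_\rho)^2$. Thus
\begin{equation}\label{slope}
|dT-\beta\,d\rho|^2=-1+\beta^2-\sigma(1-\beta z)^2 .
\end{equation}
For $\beta=0$ this is negative, so $T$ is a time function. For $\beta=z$ it is $-(1-z^2)F$. So $dz$ is timelike for $|z|<1$, and $\{z=1\}$ is a null hypersurface, with $\{z<1\}$ on its past side. Its generators are dilation orbits and come out of the singular point.

\begin{proposition}\label{visible}
Let $p\in\{z=1\}$. There is a $\tau$-line of the bolt whose points with $\tau$ small can be joined to $p$ as follows: first by a future timelike curve staying near the singular point, then by the generator through $p$.
\end{proposition}

\begin{proof}
The vector $\partial_T$ has norm $-(1-\sigma z^2)/F$, which is negative for $|z|\leq1$. Following $-\partial_T$ from $p$, we enter $\{z<-1\}$. There the metric is conformal to $-(d\log\tau)^2+h$, so we can continue along a past timelike curve to a point of the bolt. Now contract this curve by the dilations.
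\end{proof}

\subsection{A slice close to the future cone}

From now on $d=n-1\geq3$, and $\delta>0$ is small. We take the product of $(\mathcal S,\bg_*)$ with a flat cubic torus of dimension $n-4$ and side $\delta^{-1/2}$, and keep the same notation. Put
$$
u=(T-\rho)/\sqrt\delta,\qquad v=\sqrt\delta\,\rho,\qquad\text{so that}\quad z=1+\delta u/v .
$$
Let $x_1,x_2,x_3$ be normal coordinates for $\delta^{-1}(g_b+\vartheta^2)$ at a point, and let $x_4,\dots,x_d$ be flat coordinates on the torus. We have $-dT^2+d\rho^2=-2\,du\,dv-\delta\,du^2$ and $dT-z\,d\rho=\sqrt\delta\,(du-u\,dv/v)$. So, as $\delta\to0$,
\begin{equation}\label{limit}
\bg_*\longrightarrow-2\,du\,dv+v^2\sum_{i\leq3}dx_i^2+\sum_{i>3}dx_i^2
\end{equation}
smoothly on compact subsets of $\{v>0\}$. The hypersurface $\{u+v=1\}$ crosses $\{z=1\}$ at $v=1$.

\begin{proposition}\label{core}
The hypersurface $\{u+v=1,\ v\geq3/2\}$ can be closed up smoothly on its inner side by a compact spacelike piece $\Sigma_*\subset\{z<1,\ u+v\leq1\}$. Let $\mathcal K$ be the part of $\{z<1,\ u+v\leq1,\ v\leq3/2\}$ on or above $\Sigma_*$. Then every past inextendible causal curve from a point of $\mathcal K$ stays in $\mathcal K$ until it meets $\Sigma_*$, and it does meet $\Sigma_*$.
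\end{proposition}

\begin{proof}
We draw a graph $T=T(\rho)$ with slope $\beta$. At a given $z<1$ the spacelike slopes form an open interval, which contains $\max(z,0)$ by \eqref{slope}. At $v=3/2$ the given slope is $1-\delta$; it is spacelike and less than $z$. Moving inwards, raise the slope quickly to slightly more than $z$. Then keep a spacelike slope $\beta(z)>z$, equal to $0$ for $z\leq-1/2$. Since $\rho\,dz/d\rho=\beta-z$, the graph reaches the bolt at some $\rho>0$. It does so along a level set of $T$, so it is smooth there.

A past directed causal curve cannot leave $\mathcal K$ through $\{z=1\}$ or $\{u+v=1\}$, except at points of $\Sigma_*$. It also stays away from the singular point. This is clear once $T<0$. As long as $T\geq0$, $z$ decreases within a compact part of $[0,1)$, and there $|d\log\rho|\leq C|dz|$ along causal curves, by dilation invariance. So the curve lies in a compact set while it is in $\mathcal K$. As $T$ is a time function, it must reach $\Sigma_*$.
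\end{proof}

\section{Attaching a Schwarzschild end}\label{sec:end}

There are two parameters. We choose $\epsilon$ small, and then $\delta$ small depending on $\epsilon$. The symbol $o(1)$ refers to this order of limits.

\subsection{The two limit metrics}

Consider a plane wave
$$
\bg_0=-2\,du\,dv+\sum_{i=1}^da_i(v)^2dx_i^2,\qquad a_i=a\,e^{f_i},\quad\sum f_i=0 .
$$
It is vacuum if and only if $a''=-\frac ad\sum (f_i')^2$. For $v\leq3$ we take it to be the limit in \eqref{limit}, for which $a=v^{3/d}$. We cut the $f_i'$ off to zero on a short interval after $v=3$, and solve for $a$. Then $a'$ stays positive. After a constant rescaling of each $x_i$, made also in $\mathcal S$, we have
$$
a_i=r:=v+v_*\qquad\text{for }v\geq4,
$$
where $v_*\geq0$ by concavity of $a$. So $\bg_0$ is flat for $v\geq4$. For $n=4$ this step is empty and $r=v$.

Next let $\chi=(1+\delta|x|^2/4)^{-1}$, so that $\chi^2|dx|^2$ is the metric of curvature $\delta$ on $\mathbb S^d$, in a stereographic chart. Put
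$$
\bg_{\epsilon,\delta}=-(\delta-\epsilon r^{2-n})\,du^2-2\,du\,dr+r^2\chi^2|dx|^2 .
$$
For $\delta>0$ we consider this metric on the whole sphere. It is Schwarzschild with positive mass, retarded time $\sqrt\delta\,u$ and area radius $r/\sqrt\delta$. For $v\geq4$ it tends to $\bg_0$ on compact sets as $\epsilon,\delta\to0$.

Let $\Sigma=\{u+v=1\}$, with coordinates $(v,x)$. We need a function which controls the past of the ray $\{u=0,\ x=0\}$. For $v\leq4$ set
$$
U=u+\frac12\sum q_ix_i^2,\qquad q_i=\Big(\int_v^\infty a_i^{-2}\Big)^{-1},\qquad V=r .
$$
Since $q_i'=q_i^2/a_i^2$, the form $dU$ is null for $\bg_0$. For $v\geq5$ set
$$
U=u+\tfrac12\chi r|x|^2,\qquad V=r+\delta(u-U/2),\qquad X=\chi rx .
$$
The two definitions agree on $[4,5]$ when $\delta=0$, and we interpolate between them there. For $v\geq5$ we have
\begin{equation}\label{KS}
\bg_{\epsilon,\delta}=\eta+\epsilon r^{2-n}du^2,\qquad \eta=-2\,dU\,dV+|dX|^2 .
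\end{equation}
Finally put
$$
t=V+U/2,\qquad \Theta=U-\tfrac14(1+t)^{-1/4}.
$$
For $\bg_0$ with $\delta=0$, and for $\eta$, the form $dU$ is null and $\langle dU,dt\rangle=|dt|^2=-1$. Thus
\begin{equation}\label{Theta}
|d\Theta|^2\leq-\tfrac18(1+t)^{-5/4}.
\end{equation}
On the set $\Omega'=\{u+v\geq1,\ \Theta\leq1/3\}$ we have $1-v\leq u\leq U\leq7/12$. Hence $v\geq5/12$, $t\geq v/3$ and $U-u\leq v$ there. It follows that $|x|<R_0$ on $\Omega'$, with $R_0$ independent of $\epsilon$ and $\delta$.

\subsection{The shape of the neck}

\begin{proposition}\label{shape}
For small $\epsilon$ there is a closed domain $\mathcal V\subset\Sigma$ with smooth boundary, made of $\{v\leq2\}$ and $\{v\geq v_1\}$ joined by one bounded neck, with the following properties.
\begin{enumerate}
\item $\mathcal V$ contains $\{|x|\leq R_0\}$, and $v_1>6$ stays bounded as $\epsilon\to0$.
\item $\mathcal V\cap\{2<v<6\}$ does not depend on $\epsilon$. In particular it lies in a fixed cylinder $\{|x|\leq R_1\}$.
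\item On $\partial\mathcal V$, with the outward normal, $\theta^+>0$ for $\bg_0$ where $v\leq6$, and for $\bg_{\epsilon,0}$ where $v\geq6$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $w=\epsilon r^{2-n}$. The metric induced by $\bg_{\epsilon,0}$ on $\Sigma$ is
$$
(2+w)\,dr^2+r^2|dx|^2=r^2(d\zeta^2+|dx|^2),
$$
where $\zeta=\zeta(v)$ is increasing and vanishes at $v=6$. Let $e_1$ be the unit vector along $\partial_\zeta$, $e_0$ the future unit normal, and $\alpha=e_1(\log r)>0$. From $|dr|^2=-w$ we get $e_0(\log r)=(1+w)\alpha$. So $k$ has eigenvalue $(1+w)\alpha$ in the $x$ directions. Its eigenvalue $k_1$ along $e_1$ is $O(\epsilon)$ for bounded $r$.

Take a hypersurface with unit normal $\nu$, and let $\psi$ be the angle between $\nu$ and $e_1$. Let $H_e$ be its mean curvature for the Euclidean metric $d\zeta^2+|dx|^2$. Then
$$
H=H_e/r+d\alpha\cos\psi,\qquad \Tr_Sk=d(1+w)\alpha-\big((1+w)\alpha-k_1\big)\sin^2\psi .
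$$
Now $\sin^2\psi\leq2(1+\cos\psi)$ and $d\geq3$. So, for bounded $r$ and small $\epsilon$,
\begin{equation}\label{expansion}
\theta^+\geq\frac{H_e}r+d\,\alpha w+\frac\alpha2\,(1+\cos\psi).
\end{equation}

Since $d\geq3$, a catenoid of $\R^{d+1}$ lies in a slab. Its ends approach the two faces at the rate $|x|^{2-d}$, with corresponding decay of derivatives. Take a catenoid with axis $\{x=0\}$, waist larger than $R_0$, and slab $\{0<\zeta<\zeta_1\}$. Let $\mathcal V$ be the side which contains the axis. Then $H_e=0$ and $\theta^+>0$.

Cutting an end off to its limit plane, between radii $\Lambda$ and $2\Lambda$, creates $H_e=O(\Lambda^{-d})$. On the lower end $\cos\psi$ is close to $1$, and the last term of \eqref{expansion} absorbs this error for a large $\Lambda$ independent of $\epsilon$. On the upper end we use the term $d\alpha w$, with $\Lambda$ depending on $\epsilon$. We define $v_1$ by $\zeta(v_1)=\zeta_1$.

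The lower sheet is now $\{v=6\}$ for large $|x|$. For $\bg_0$, each level set of $v$ has $\theta^+=\sqrt2\,d\,a'/a>0$, and the data are invariant under translations in $x$. So, further out, we may let the lower sheet descend from $v=6$ to $v=2$ as a slowly varying graph over $x$, keeping $\theta^+>0$.
\end{proof}

\subsection{The data}

On $\Sigma\cap\{|x|<R_1+3\}$ we use cutoffs in $v$ to define smooth data $D'$. They are induced by $\bg_*$ for $v\leq7/3$ and by $\bg_{\epsilon,\delta}$ for $v\geq14/3$. On compact sets they are $o(1)$ close, with all derivatives, to the vacuum data induced by $\bg_0$. So $\Phi(D')$ is small and supported in $\{7/3\leq v\leq14/3\}$.

Take a fixed domain $A\subset\{2<v<5\}$ whose interior contains the part of this slab with $|x|\leq R_1+2$. Take a ball $B\subset A\cap\{|x|>R_1+1\}$. Let $y$ be $-\Phi(D')$, cut off between $|x|=R_1+1$ and $|x|=R_1+2$. Proposition \ref{small} gives smooth vacuum data on the tube
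$$
\Sigma\cap\{|x|<R_1+1\}.
$$
They are those of $\bg_*$ for $v\leq2$ and those of $\bg_{\epsilon,\delta}$ for $v\geq5$. They are $o(1)$ close to those of $\bg_0$ in $C^j_{loc}$, with $j$ as large as we wish. We call them the {\it neck data}. As $A$ is compact, the two equalities persist slightly beyond $v=2$ and $v=5$.

We now assemble a manifold $M_0$ with compact boundary from three pieces.
\begin{itemize}
\item In $\mathcal S$ we take $\Sigma_*$ together with $\{u+v=1,\ 3/2\leq v\leq2\}$, over all angles.
\item We take $\mathcal V\cap\{2<v<v_1\}$, with the neck data for $v\leq5$ and the data of $\bg_{\epsilon,\delta}$ for $v\geq5$.
\item In Schwarzschild we take $\{u+v=1,\ v\geq v_1\}$, over the whole sphere, and bend it to a static slice far away.
\end{itemize}
The bending is done where $v>v_1+2$ and $f:=\delta-\epsilon r^{2-n}$ is positive. There a graph $u(r)$ is spacelike if $0<-u'<2/f$, and static if $-u'=1/f$. We let $-u'$ pass from $1$ to $1/f>1$.

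The data on $M_0$ are vacuum and extend as vacuum data a little beyond $\partial M_0$. We claim that $\theta^+>0$ on $\partial M_0$. Consider a bounded part of the chart containing the neck. There the claim follows from Proposition \ref{shape} by continuity. For $v\leq6$ the hypersurface is fixed and the data are $o(1)$ close to those of $\bg_0$. For $v\geq6$ we let $\delta\to0$ with $\epsilon$ fixed. The rest of $\partial M_0$ lies in the section $\{v=2\}$ of $\mathcal S$ and in the sphere $\{v=v_1\}$. On each of these $\theta^+$ is constant by symmetry, hence positive too.

Let $E$ be the disc bundle of degree three over $\mathbb S^2$. The boundary $\partial M_0$ is the connected sum of $\partial E\times\mathbb T^{n-4}$ with $\mathbb S^d$, so it bounds $W=E\times\mathbb T^{n-4}$. We apply Theorem \ref{thglue} to $M=M_0\cup W$, with $W'$ very close to $W$. This gives smooth complete vacuum data satisfying (1) of Theorem \ref{thmain}. For $n=4$, $M$ is the double of $E$ minus a point, and this double is $\mathbb{CP}^2\#\overline{\mathbb{CP}^2}$.

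\section{Incomplete null infinity}\label{sec:scri}

Fix $u_0$, independent of $\epsilon$, with $u_0<-v_1$. Put
$$
\Omega=\{u+v\geq1,\ u\geq u_0,\ \Theta\leq1/4\}\subset\Omega'.
$$
We first evolve the neck data. These include a piece with $v\leq1$, which lies on or beyond the cone $\{z=1\}$. Its future will be removed afterwards.

\begin{proposition}\label{evol}
There is a smooth vacuum metric $\bg$ on $\Omega$ which induces the neck data on $\Sigma\cap\Omega$ and equals $\bg_{\epsilon,\delta}$ for $u\leq-4$. It is $o(1)$ close to $\bg_0$ in $C^1$ on compact sets. For $v\geq5$, in the coordinates $(U,V,X)$,
\begin{equation}\label{decay}
|\bg-\eta|+|\partial\bg|\leq o(1)\,t^{-3/2}.
\end{equation}
The functions $t$ and $\Theta$ increase along future causal curves of $\bg$.
\end{proposition}

\begin{proof}
Let $\widehat\bg$ interpolate between $\bg_0$ for $v\leq4$ and $\bg_{\epsilon,\delta}$ for $v\geq5$. We solve the Einstein equations for $\bg=\widehat\bg+\bh$ in the wave map gauge with target $\widehat\bg$. The Cauchy data of $\bh$ are small and vanish for $v\geq5$.

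Fix a large $t_0$. The set $\Omega'\cap\{t\leq t_0\}$ is compact. For $\bg_0$ its boundary is piecewise spacelike, with past part in $\Sigma$. By Cauchy stability, $\bh$ exists on this set and is $o(1)$ with as many derivatives as we need. The gauge condition propagates, so $\bg$ is vacuum. By finite speed of propagation, $\bh=0$ for $u\leq-4$.

For $t\geq t_0$ we use the Minkowskian coordinates $t$ and $Y=(X,V-U/2)$. In them $u$ and $r$ are homogeneous of degree one. They are smooth, uniformly in $\delta$, on a conic neighbourhood of the ray $\{U=0,X=0,V>0\}$. Multiply the term $\epsilon r^{2-n}du^2$ of \eqref{KS} by a homogeneous cutoff supported in this neighbourhood. We obtain a metric $\widehat\bg$ on all of $\{t\geq t_0\}$, with $|\partial^j(\widehat\bg-\eta)|\leq C_j\epsilon\,t^{-2-j}$. If $t_0$ is large, it is still $\bg_{\epsilon,\delta}$ near $\{u\geq u_0,\ \Theta\leq1/3\}$, because $U$ is bounded and $|X|^2\leq Ct$ on that set.

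Cut off the data of $\bh$ on $\{t=t_0\}$ between $\Theta=1/4$ and $\Theta=1/3$. They are then supported in a fixed ball. Proposition \ref{global} gives a global solution $\bh$, supported in $\{|Y|\leq t+C\}$. In $\{\Theta\leq1/3\}$ we have $t-|Y|\leq U\leq1$, so $t-|Y|$ is bounded on the support of $\bh$. Therefore \eqref{decay} holds in this whole region. By \eqref{Theta}, $d\Theta$ is timelike there for both $\bg$ and $\widehat\bg$.

Consequently the cutoff of the data has no influence on $\{\Theta\leq1/4\}$. In that set $\bh$ is supported in $\{u\geq-4\}$, where $\widehat\bg$ is vacuum. So the equation solved there is the reduced vacuum equation, the gauge condition propagates, and $\bg$ is vacuum on $\Omega$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thmain}]
Let $\mathcal M$ be the maximal development of $(M,g,k)$. By the uniqueness theory of \cite{CBG}, any vacuum development of an open subset of $M$ embeds in $\mathcal M$.

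The sets $\Omega\cap\{t\leq\mathrm{const}\}$ are compact. So every past inextendible causal curve in $\Omega$ reaches $\Sigma$ or $\{u=u_0\}$. The set $\Gamma=\Sigma\cap\Omega\cap\{v\leq1\}$ is compact, and its causal future $J^+(\Gamma)$ in $\Omega$ is closed. Let $\mathcal W$ be the union of three regions:
\begin{itemize}
\item $\Omega\setminus J^+(\Gamma)$;
\item the region $\mathcal K$ of Proposition \ref{core}, attached along $\Sigma\cap\Omega\cap\{1<v\leq3/2\}$;
\item the part $\{u\leq u_0\}$ of Schwarzschild to the future of our slice.
\end{itemize}
The junctions are smooth, by local uniqueness and Proposition \ref{evol}. Every past inextendible causal curve in $\mathcal W$ reaches a part of $M_0$ left unchanged by Theorem \ref{thglue}. So the interior of $\mathcal W$ embeds in $\mathcal M$.

Let $c_j$ be the ingoing radial null geodesic of $(\Omega,\bg)$ issued from $(u,v,x)=(u_0,j,0)$ with $\dot u=1$. Initially $U=u_0$, $X=0$, $\dot U=1$, $\dot X=0$ and $\dot V=\frac12\epsilon r^{2-n}$. By \eqref{decay}, the Christoffel symbols near $c_j$ are $O(j^{-3/2})$. So for large $j$ the geodesic stays in $\Omega$ and reaches $U=1/5$ at an affine parameter less than $1-u_0$. Meanwhile $X$ and $V$ change by amounts which tend to $0$ as $j\to\infty$.

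The curve $x=0$, $u=\frac1{10}(1-v^{-1/4})$, $v\geq1$, starts on $\Gamma$ and lies in $\Omega$. It is timelike by Proposition \ref{evol}, because $du/dv=v^{-5/4}/40$ dominates the error in \eqref{decay}. On it $X=0$ and $U<1/10$. Consider the point of $c_j$ with $U=1/5$, and the point of this curve where $V$ is smaller by $1$. The straight segment between them is timelike for large $j$. Thus $c_j$ enters $J^+(\Gamma)$.

The geodesic starts outside $J^+(\Gamma)$, since $u\geq-4$ on that set. So it first meets $J^+(\Gamma)$ at a parameter $s_j\in(0,1-u_0)$, and $c_j([0,s_j))\subset\mathcal W$.

There is a causal curve from some $p\in\Gamma$ to $c_j(s_j)$. We claim that $v(p)=1$. Otherwise, sliding $p$ a little within $\Sigma$ would give $c_j(s_j)\in I^+(\Gamma)$, against the minimality of $s_j$. So $p$ lies on the cone $\{z=1\}$ of $\mathcal S$.

Let $\beta$ be the bolt line given by Proposition \ref{visible}, at the same point of the torus as $p$. Each point $\beta(\tau)$ with $\tau$ small lies in $\mathcal K$. It is joined to $c_j(s_j)$ by a causal curve through $p$ which begins with a timelike arc. A small deformation gives a timelike curve from $\beta(\tau)$ to $c_j(s)$, for some $s<s_j$. This curve avoids $J^+(\Gamma)$, as its endpoint does. So it crosses $\Sigma$ at a point with $v>1$, and it lies in $\mathcal K$ before that. It is therefore a curve of $\mathcal M$.

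We have shown that, in $\mathcal M$, the past of $c_j([0,s_j))$ contains $\beta(\tau)$ for all small $\tau$. The line $\beta$ is a timelike geodesic, and along it the Kretschmann scalar is $C\tau^{-4}$ with $C>0$. This is (3).

Suppose that $c_j$ extended in $\mathcal M$ to a point $q$ at parameter $s_j$. Then $\beta(\tau)$ would lie, for all small $\tau$, in the compact set $J^-(q)\cap J^+(M)$, on which the curvature is bounded. This is impossible. So the maximal geodesics $c_j$ of $\mathcal M$ have affine length less than $1-u_0$.

Finally, continue them to the past in the exact Schwarzschild region, up to any earlier cone $\{u=u_1\}$. This adds a bounded length and changes the normalization by a factor tending to $1$. Passing to the retarded time $\sqrt\delta\,u$ only multiplies all lengths by a constant. This proves (2).
\end{proof}

\section{Appendix: Small perturbations near the light cone}

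We recall the vector field argument used above; see \cite[Chapter 6]{Hormander} for the method. We work on $\{t\geq t_0\}\subset\R^{1+n}$, with $t_0\geq1$, coordinates $(t,Y)$ and Minkowski metric $\eta$. We denote by $\widehat\Ric$ the Ricci operator reduced in the wave map gauge with target $\widehat\bg$, and we put $q=1+\big|t-|Y|\big|$.

\begin{proposition}\label{global}
Let $n\geq4$ and $l=2n+8$. Assume $|\partial^j(\widehat\bg-\eta)|\leq\epsilon_1t^{-2-j}$ for $j\leq l+3$. Take smooth Cauchy data for $\bh$ at $t=t_0$, supported in a fixed ball and of norm at most $\epsilon_1$ in $H^{l+1}\times H^l$. If $\epsilon_1$ is small, the equation $\widehat\Ric(\widehat\bg+\bh)=\Ric(\widehat\bg)$ has a global smooth solution, supported in $\{|Y|\leq t+C\}$, with
$$
|\bh|+|\partial\bh|\leq C\epsilon_1t^{-3/2}q^{1/2}.
$$
\end{proposition}

\begin{proof}
The equation is solved by $\bh=0$, and it has the form $\bg^{\mu\nu}\partial_\mu\partial_\nu\bh=\mathcal F$. Here $\mathcal F$ is a sum of terms
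$$
\partial\bh\,\partial\bh,\qquad\partial\widehat\bg\,\partial\bh,\qquad(\partial^2\widehat\bg)\,\bh,\qquad(\partial\widehat\bg)^2\,\bh,
$$
with coefficients smooth in $(\widehat\bg,\bh)$. The support of $\bh$ spreads at the speed of light of $\widehat\bg$, which is $1+O(t^{-2})$. This gives the claim on the support.

Let $Z$ run over the Poincar\'e fields and the scaling field, and let $E(t)=\sum_{|I|\leq l}\|\partial Z^I\bh(t)\|_{L^2}$. For $|I|\leq l/2+2$, the Klainerman--Sobolev inequality and a radial integration from the edge of the support give
$$
|\partial Z^I\bh|\leq CEt^{-3/2}q^{-1/2},\qquad |Z^I\bh|\leq CEt^{-3/2}q^{1/2},
$$
since $(n-1)/2\geq3/2$. We also have the Hardy inequality $\|q^{-1}Z^I\bh\|_{L^2}\leq CE$ for $|I|\leq l$, and the pointwise bound $q\,|\partial^2f|\leq C\sum_{|I|\leq1}|\partial Z^If|$.

Commute the equation with $Z^I$, $|I|\leq l$, and assume that $E$ is small. In each product of terms in $\bh$, estimate all factors but the one with most derivatives pointwise. In a product $Z^{I'}\bh\;\partial^2Z^{I''}\bh$ the second factor supplies $q^{-1}$. This either cancels the growth $q^{1/2}$ or allows the use of the Hardy inequality. Terms containing $\widehat\bg-\eta$ carry a factor $\epsilon_1t^{-2}$. In the last two types of terms of $\mathcal F$ this factor is $\epsilon_1t^{-4}\leq C\epsilon_1t^{-3}q^{-1}$. Altogether,
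$$
\|\bg^{\mu\nu}\partial_\mu\partial_\nu Z^I\bh\|_{L^2}+\|\partial\bg\|_{L^\infty}E\leq C(\epsilon_1+E)\,t^{-3/2}E .
$$
As $t^{-3/2}$ is integrable, the energy inequality and a continuity argument give $E\leq C\epsilon_1$ for all $t$. Global existence, smoothness and the decay follow.
\end{proof}

\end{document}
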